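# Strong existence and uniqueness of Busemann functions in the corner growth model in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider directed last-passage percolation on $\mathbb Z^d$, $d\ge2$, with general i.i.d. weights. We show that each interior direction outside the percolation cone carries exactly one generalized Busemann function. It is a function of the weights, and its geodesics coalesce and have the given asymptotic direction. The shape function is continuously differentiable and strictly concave on these directions. Only moment assumptions are made: the weights may be bounded or have atoms.

## 1. Introduction

In the *corner growth model*, or *directed last-passage percolation*, i.i.d. weights are placed on the vertices of $\mathbb Z^d$. The passage time between two ordered points is the largest total weight of a path joining them with steps $e_1,\dots,e_d$, and maximizing paths are called geodesics. Semi-infinite geodesics and stationary states of the model are studied through *generalized Busemann functions*. These are stationary fields of increments that solve the same recursion as differences of passage times to a distant point.

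Such fields can be obtained by compactness, as in Damron and Hanson [11] and Georgiou, Rassoul-Agha and Seppäläinen [12] in the plane, and in Groathouse, Janjigian and Rassoul-Agha [13] in all dimensions. Compactness gives only *weak existence*: the field lives on an enlarged probability space. *Strong existence* means that it is a function of the weights. *Strong uniqueness* means that two fields with the same slope, driven by the same weights, coincide.

In the plane these questions are settled. Newman [21] and Licea and Newman [17] treated first-passage percolation, with existence of directed geodesics resting on a curvature hypothesis. Ahlberg and Hoffman [1] obtained strong existence and uniqueness without such hypotheses. Janjigian, Rassoul-Agha and Seppäläinen [14] did so for the planar corner growth model, among Busemann functions with coalescing geodesics. OpenAI [22] recently proved differentiability and strict convexity of the planar exponential first-passage shape. Differentiability was extended to the planar corner growth model in [15]. Its consequences for geodesics are developed in [16], where planar strict concavity is announced.

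The uniqueness proofs above depend on the ordering of planar paths. As pointed out in [14], strong existence and uniqueness have remained open in non-planar settings. The results of Alexander [3] on geodesics in general dimension are conditional on unproven curvature and fluctuation hypotheses.

We prove strong existence and uniqueness in every dimension, with no hypothesis on the limit shape and no coalescence or adaptedness hypothesis on the Busemann function. Coalescence, differentiability and strict concavity are conclusions. When there is no percolation cone, for instance when the weights are continuous, we classify all generalized Busemann functions.

Planarity is replaced by an upper tail estimate, Theorem 3.4. Along a sequence of scales, with probability bounded below, the passage time exceeds the shape function by any prescribed multiple of its mean shortfall. A path this good attracts the geodesics of every Busemann function of that direction, and this forces uniqueness.

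The estimate is proved in two stages. An entropy argument shows that the weight collected along a geodesic has oscillations of polynomial size. We then let the wandering of the geodesic define a family of norms, which substitute for the unknown curvature of the shape. In these norms we convert oscillations into gains in the prescribed direction.

Several ingredients have predecessors. Modifying weights along a geodesic goes back to van den Berg and Kesten [7], and deducing fluctuations from inexpensive perturbations is the method of Chatterjee [9]. Proposition 6.4 follows the scheme of Alexander's convex hull approximation [2], and resembles Chayes's bound for critical first-passage percolation [10]. Our special scales are a form of Pólya peaks; compare the record scales of Basu, Sidoravicius and Sly [5]. Multiscale path counting combined with the van den Berg–Kesten inequality is also central to [22, 15].

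We do not treat directions in the percolation cone, weights with a heavy lower tail, or undirected models. Point-to-point Busemann limits are obtained for most targets in a given direction, not along every sequence.

### 1.1. Outline

Section 2 describes the model and the results we quote, and Section 3 states the main results. Section 4 deduces strong existence and uniqueness from the upper tail estimate, which is proved in Sections 5 and 6. Section 7 proves strict concavity and the classification. Appendix A contains three technical lemmas.

### 1.2. Notation and conventions

The $\ell^1$, $\ell^2$ and $\ell^\infty$ norms are $|x|$, $|x|_2$ and $|x|_\infty$. Inequalities between vectors and the integer part $\lfloor x\rfloor$ are coordinatewise. The *level* of $x$ is $\ell(x)=x_1+\dots+x_d$. Shannon entropy, mutual information and relative entropy are written $H$, $\mathrm I$ and $\mathrm{Ent}$. Constants $c,C\in(0,\infty)$ may change from line to line and may depend on $d$, the weight distribution and the directions fixed in the argument.

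## 2. Setting and past results

### 2.1. Probability space

Let $d\ge2$ and $\Omega=\mathbb R^{\mathbb Z^d}$, with shifts $(\tau_z\omega)_x=\omega_{x+z}$. Under $\mathbb P$ the weights $\omega_x$ are i.i.d. and not constant. Throughout we assume
$$\mathbb E[(\omega_0^+)^{d+\varepsilon_0}]<\infty\ \text{ for some }\varepsilon_0>0,\qquad \mathbb E[(\omega_0^-)^{q}]<\infty\ \text{ for all }q<\infty. \tag{2.1}$$
An *extension* is a probability space with a measure-preserving $\mathbb Z^d$-action and an equivariant measure-preserving map to $(\Omega,\mathbb P)$. We keep the symbols $\mathbb P$, $\tau$ and $\omega$ on an extension.

### 2.2. Last-passage percolation

Paths have steps in $\{e_1,\dots,e_d\}$ and are indexed by level. A finite path collects the weights of all its vertices except the last. For $x\le y$, $L_{x,y}$ is the largest weight of a path from $x$ to $y$. It depends only on the levels $\ell(x),\dots,\ell(y)-1$.

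For $h\in\mathbb R^d$, the *$h$-weight* of a path from $x$ to $y$ is its weight plus $h\cdot(y-x)$, and
$$W^h_{x,y}=L_{x,y}+h\cdot(y-x).$$

Martin [19] proved that for i.i.d. $Y_x\ge0$, with the maximum taken over $n$-step paths from the origin,
$$\mathbb E\max_\pi\sum_{x\in\pi}Y_x\le C_d\,n\int_0^\infty\mathbb P(Y_0>s)^{1/d}\,ds. \tag{2.2}$$

We also use the BK inequality [6], in the form for general product spaces [4]. For increasing events $A_1,\dots,A_k$ that depend on finitely many weights, the event $A_1\circ\dots\circ A_k$ that they are witnessed by disjoint sets of sites has probability at most $\prod_i\mathbb P(A_i)$.

### 2.3. Limit shape

By [20, Theorem 5.1] there is a continuous, concave, positively homogeneous function $g$ on $\mathbb R_+^d$ such that almost surely $L_{0,x}=g(x)+o(|x|)$ as $|x|\to\infty$. By (2.2) and truncation the same holds in $L^1$. Superadditivity gives $\mathbb EL_{0,x}\le g(x)$.

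Let $\mathcal U=\{\xi\in\mathbb R_+^d:|\xi|=1\}$ and let $\omega^*\le\infty$ be the essential supremum of $\omega_0$. The directions with $g(\xi)=\omega^*$ form the *percolation cone*. By a first moment bound it is empty if $\mathbb P(\omega_0=\omega^*)<1/d$. We work with the relatively open set
$$\mathcal U_0=\{\xi\in\operatorname{ri}\mathcal U:g(\xi)<\omega^*\}.$$
The superdifferential of $g$ at $\xi$ is
$$\partial g(\xi)=\{\mathbf m\in\mathbb R^d:\ \mathbf m\cdot\xi=g(\xi),\ \ \mathbf m\cdot x\ge g(x)\text{ for all }x\in\mathbb R^d_+\}.$$

### 2.4. Recovering cocycles and Busemann functions

A *generalized Busemann function* is a family of integrable random variables $B(x,y)$, $x,y\in\mathbb Z^d$, on an extension, that is a shift-covariant cocycle and recovers the weights. That is, almost surely,
$$B(x,y)\circ\tau_z=B(x+z,y+z),\qquad B(x,y)+B(y,z)=B(x,z),\qquad \min_iB(x,x+e_i)=\omega_x.$$
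It is *forward measurable* if $B(x,y)$ is a function of $\{\omega_z:z\ge u\}$ whenever $x,y\ge u$. Recovery can be rewritten as
$$B(x,v)=\omega_x+\max_iB(x+e_i,v). \tag{2.3}$$

A *$B$-geodesic* is a path $\gamma$ with $B(\gamma_t,\gamma_{t+1})=\omega_{\gamma_t}$ at each step. A semi-infinite one starts from every site. The weight of any path from $x$ to $y$ is at most $B(x,y)$, with equality exactly for $B$-geodesics. Hence the mean vector $\mathbf m(B)=(\mathbb EB(0,e_i))_{i\le d}$ satisfies
$$\mathbf m(B)\cdot x\ge g(x)\qquad\text{for all }x\in\mathbb R_+^d. \tag{2.4}$$
In the terminology of [14], $-\mathbf m(B)$ is the mean tilt.

## 3. Main results

### 3.1. Strong existence and uniqueness

**Theorem 3.1.** *Let $\xi\in\mathcal U_0$. Then $g$ is differentiable at $\xi$, and there is a forward measurable generalized Busemann function $B^\xi$ on $\Omega$ with $\mathbf m(B^\xi)=\nabla g(\xi)$. It has the following properties.*

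(a) (Strong uniqueness) *If $B$ is a generalized Busemann function on any extension and $\mathbf m(B)=\nabla g(\xi)$, then $B=B^\xi(\omega)$ almost surely.*

(b) (Coalescence) *Almost surely, any two semi-infinite $B^\xi$-geodesics meet infinitely often. For each such geodesic $\gamma$ and all $x,y$, we have $B^\xi(x,y)=L_{x,\gamma_n}-L_{y,\gamma_n}$ for large $n$. If the weights have no atoms, there is exactly one such geodesic from each site, and they all coalesce.*

(c) (Direction) *Almost surely, every semi-infinite $B^\xi$-geodesic satisfies $\gamma_n/n\to\xi$.*

(d) (Continuity) *For all $x,y$, the map $\xi\mapsto B^\xi(x,y)$ is continuous from $\mathcal U_0$ to $L^1(\mathbb P)$.*

(e) (Busemann limit) *With $Q_{n,\varepsilon}=\lfloor n\xi\rfloor+\{1,\dots,\lceil\varepsilon n\rceil\}^d$,*
$$\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1{\#Q_{n,\varepsilon}}\sum_{z\in Q_{n,\varepsilon}}\mathbb E\big|L_{x,z}-L_{y,z}-B^\xi(x,y)\big|=0 .$$

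When the weights have atoms, (b) implies that the $B^\xi$-geodesics defined by any fixed tie-breaking rule coalesce. As a factor of an i.i.d. field, $B^\xi$ is mixing under every nonzero shift.

**Theorem 3.2.** *The function $g$ is not affine on any nondegenerate segment in $\mathcal U_0$.*

By Theorem 3.1(d) we may take $B^\xi(\omega)$ jointly measurable in $(\xi,\omega)$. The next result is the counterpart of the planar ergodic decomposition in [14].

**Theorem 3.3.** *Assume that the percolation cone is empty. For every generalized Busemann function $B$ on any extension there is a shift-invariant random direction $\zeta\in\operatorname{ri}\mathcal U$ such that $B=B^\zeta(\omega)$ almost surely. In particular, the ergodic generalized Busemann functions are in bijection with $\operatorname{ri}\mathcal U$.*

### 3.2. The upper tail estimate

**Theorem 3.4.** *Let $\xi\in\mathcal U_0$ and $1\le K<\infty$. There are $p>0$ and sequences $t_j\to\infty$ and $a_j\to\infty$ such that, with $v_j=\lfloor t_j\xi\rfloor$,*
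$$\mathbb P\big(L_{0,v_j}\ge t_jg(\xi)+a_j\big)\ge p\qquad\text{and}\qquad\mathbb E\big(L_{0,v_j}-t_jg(\xi)\big)^-\le a_j/K .$$

## 4. Strong existence and uniqueness of generalized Busemann functions

In this section we assume Theorem 3.4 and prove all of Theorem 3.1 except part (c).

### 4.1. Backward independence

We first show that a generalized Busemann function cannot carry information about the weights behind it.

**Lemma 4.1.** *Let $B^1,B^2$ be generalized Busemann functions on one extension. For each $N$, the weights $\{\omega_x:\ell(x)<N\}$ are independent of*
$$\mathcal H_N=\sigma\big(\omega_x,\,B^1(x,y),\,B^2(x,y):\ \ell(x),\ell(y)\ge N\big).$$

*Proof.* Order $\mathbb Z^d$ by level and then lexicographically, and write $\succ$ for this shift-invariant order. Let $f$ be bounded and measurable. Let $F$ be a bounded Lipschitz function of finitely many $\omega_x$ and $B^i(x,y)$ with $x,y\succ0$. It suffices to prove that $\operatorname{Cov}(f(\omega_0),F)=0$, since the lemma then follows by adding sites one at a time.

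Let $Q=\{0,\dots,n\}^d$. Let $\Xi$ list the values $B^i(z,0)$, rounded down to multiples of $1/n$, for $i=1,2$ and those $z\in Q$ with $\max_jz_j=n$. Since $\mathbb E|B^i(z,0)|\le Cn$, we have $H(\Xi)\le Cn^{d-1}\log n$.

The recursion (2.3) does not increase errors in the supremum norm. So for $x\in Q$, $B^i(x,0)$ is within $1/n$ of a function of $\Xi$ and $\{\omega_y:y\in Q,\ y\ge x\}$. By independence of the weights and the chain rule,
$$\sum_{w\in Q}\mathrm I\big(\omega_w\,;\ \Xi,(\omega_y)_{y\in Q,\,y\succ w}\big)=\mathrm I\big((\omega_y)_{y\in Q};\Xi\big)\le H(\Xi)=o(n^d).$$
Hence some $w\in[n/4,3n/4]^d$ contributes $o(1)$ to the sum. By Pinsker's inequality, $\operatorname{Cov}(f(\omega_w),F\circ\tau_w)=o(1)$. This covariance does not depend on $w$, so it is zero. ∎

### 4.2. Strong uniqueness

**Proposition 4.2.** *Let $\xi\in\mathcal U_0$. Let $B^1,B^2$ be generalized Busemann functions on one extension with $\mathbf m(B^i)\cdot\xi=g(\xi)$. Then almost surely $B^1=B^2$, and any two semi-infinite $B^1$-geodesics meet infinitely often.*

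*Proof.* Decompose the law of $(\omega,B^1,B^2)$ into ergodic components. In almost every component the weights have law $\mathbb P$, because $\mathbb P$ is ergodic. By (2.4), almost every component also satisfies the hypothesis on the means. We may therefore assume ergodicity.

Apply Theorem 3.4 with $K=20$. Drop the index $j$, and put $N=\ell(v)$ and $U^i(x)=B^i(x,v)-tg(\xi)$. We have $\mathbb EU^i(0)=O(1)$ and $U^i(0)\ge L_{0,v}-tg(\xi)$. Therefore $\mathbb E[U^i(0)^+]\le a/20+O(1)$.

Fix $r\in\mathbb N$ and define
$$G=\{|B^i(x,0)|\le a/4\text{ for all }i\text{ and }|x|_\infty\le r\},\qquad E=\{U^i(x)\ge a/2\text{ for some }i\text{ and }|x|_\infty\le r\}.$$
As $j\to\infty$ we have $\mathbb P(G)\to1$, and Markov's inequality gives $\mathbb P(E)\le2/5+o(1)$. Let
$$A^0=\{L_{0,v}\ge tg(\xi)+a\},\qquad A^i=\{U^i(0)\ge a\}\supset A^0\quad(i=1,2).$$

Condition on $\mathcal H_N$. By (2.3), for $\ell(x)<N$,
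$$U^i(x)=\max\{L_{x,y}+U^i(y):y\ge x,\ \ell(y)=N\}.$$
So $E$ and the $A^i$ are increasing events of finitely many weights below level $N$. These weights are conditionally i.i.d. by Lemma 4.1. The BK inequality gives, for $i=0,1,2$,
$$\mathbb P\big(A^i\setminus(A^i\circ E)\mid\mathcal H_N\big)\ge\mathbb P(A^i\mid\mathcal H_N)\big(1-\mathbb P(E\mid\mathcal H_N)\big)\ge p\big(1-\mathbb P(E\mid\mathcal H_N)\big).$$
Thus for large $j$ each event $G^i=G\cap A^i\setminus(A^i\circ E)$ has probability at least $p/2$.

*Step 1: geodesics of one cocycle meet.* Let $i\in\{1,2\}$. On $G^i$, each $B^i$-geodesic from $0$ to level $N$ witnesses $A^i$, and each one from a site of $[-r,r]^d$ witnesses $E$. So any two such paths intersect.

Let $r\to\infty$. With probability at least $p/2$, every semi-infinite $B^i$-geodesic from $0$ meets every other semi-infinite $B^i$-geodesic. By ergodicity, almost surely some site $z$ has this property in place of $0$.

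Any semi-infinite $B^i$-geodesic $\gamma$ meets one from $z$. By concatenation, a tail of $\gamma$ is then a tail of a $B^i$-geodesic from $z$. The latter meets every tail of any other semi-infinite $B^i$-geodesic $\gamma'$. Hence $\gamma$ and $\gamma'$ meet infinitely often.

*Step 2: there is a common geodesic.* On $G^0$, let $\pi$ be a geodesic from $0$ to $v$, and let $\gamma$ be a semi-infinite $B^i$-geodesic from $0$. The path $\pi$ witnesses $A^0$, and the part of $\gamma$ from level $r$ to level $N$ witnesses $E$. So they meet at a site $z$ of level at least $r$.

Then $B^i(0,z)=L_{0,z}$, and the first $r$ steps of $\pi$ form a $B^i$-geodesic. This holds for both $i$. Let $r\to\infty$ and use compactness and ergodicity. Almost surely some semi-infinite path $\pi^*$ is a geodesic of both $B^1$ and $B^2$.

*Step 3: conclusion.* The function $\varphi(x)=B^1(x,0)-B^2(x,0)$ is nondecreasing along $B^1$-geodesics and nonincreasing along $B^2$-geodesics. It therefore equals a constant $\varphi^*$ on $\pi^*$. From any $x$, a $B^1$-geodesic and a $B^2$-geodesic both reach $\pi^*$, by Step 1. Hence $\varphi^*\le\varphi(x)\le\varphi^*$, and $B^1=B^2$. ∎

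### 4.3. Strong existence

We use a vanishing discount, as in the construction of correctors in [8]. Fix $\xi\in\mathcal U_0$ and $\mathbf m\in\partial g(\xi)$. For $\varepsilon>0$ let $\mathbf m_\varepsilon=\mathbf m+(\varepsilon,\dots,\varepsilon)$ and
$$u_\varepsilon(x)=\sup_{y\ge x}\big[L_{x,y}-\mathbf m_\varepsilon\cdot(y-x)\big],\qquad B_{\mathbf m,\varepsilon}(x,y)=u_\varepsilon(x)-u_\varepsilon(y)+\mathbf m_\varepsilon\cdot(y-x).$$
The shape theorem shows that $0\le u_\varepsilon<\infty$. We have $B_{\mathbf m,\varepsilon}(x,x+e_i)\ge\omega_x$ for all $i$, with equality for some $i$ when $u_\varepsilon(x)>0$.

The difference $u_\varepsilon(0)-u_\varepsilon(e_i)$ has an integrable negative part. Truncating $u_\varepsilon$ and using monotone convergence shows that it has mean zero. So $B_{\mathbf m,\varepsilon}$ has mean vector $\mathbf m_\varepsilon$.

As $\varepsilon\downarrow0$, $u_\varepsilon$ increases to a limit $u_0$. Theorem 3.4 gives $\mathbb P(u_0(0)=\infty)>0$. Since $u_0(e_i)=\infty$ implies $u_0(0)=\infty$, this event is invariant up to null sets and has probability one. Thus recovery at a given site holds with probability tending to one.

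*Proof of Theorem 3.1: existence, differentiability, (a) and (b).* Take $\mathbf m,\mathbf m'\in\partial g(\xi)$ and $\varepsilon_n,\varepsilon_n'\to0$. The triples $(\omega,B_{\mathbf m,\varepsilon_n},B_{\mathbf m',\varepsilon'_n})$ are stationary and tight. In any limit point $(\omega,B,B')$, both $B$ and $B'$ are generalized Busemann functions.

By Fatou's lemma $\mathbf m(B)\le\mathbf m$. All coordinates of $\xi$ are positive, so (2.4) forces $\mathbf m(B)=\mathbf m$. Likewise $\mathbf m(B')=\mathbf m'$. Proposition 4.2 gives $B=B'$.

Hence $\mathbf m=\mathbf m'$, which proves differentiability. Moreover $B_{\mathbf m,\varepsilon}$ is Cauchy in probability as $\varepsilon\to0$. Its limit $B^\xi$ is a forward measurable generalized Busemann function on $\Omega$ with mean vector $\nabla g(\xi)$.

Part (a) and the first claim of (b) are now Proposition 4.2. For large $n$ there are $B^\xi$-geodesics from both $x$ and $y$ to $\gamma_n$, which gives the second claim. Without atoms, distinct paths with the same endpoints almost surely have different weights, which gives the third. ∎

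**Lemma 4.3.** *Let $\xi\in\mathcal U_0$. Let $B_n$ be random cocycles, defined on sets that exhaust $\mathbb Z^d$, with $B_n(x,x+e_i)\ge\omega_x$. Suppose that for each $x$ recovery at $x$ holds with probability tending to one, and*
$$\limsup_n\sum_i\xi_i\,\mathbb EB_n(x,x+e_i)\le g(\xi).$$
*Suppose also that all weak limit points of $(\omega,B_n)$ are stationary. Then $B_n(x,y)\to B^\xi(x,y)$ in $L^1$.*

*Proof.* The sequence is tight. By Fatou's lemma, (2.4) and Proposition 4.2, its only limit point is $(\omega,B^\xi(\omega))$. Convergence in law, jointly with $\omega$, to a function of $\omega$ implies convergence in probability. Scheffé's lemma, applied to the nonnegative variables $B_n(x,x+e_i)-\omega_x$, gives convergence in $L^1$. ∎

*Proof of Theorem 3.1(d) and (e).* A concave function that is differentiable on an open set is $C^1$ there. So Lemma 4.3 applies to $B^{\xi_n}$ when $\xi_n\to\xi$, and (d) follows.

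For (e), let $z$ be uniform on $Q_{n,\varepsilon}$ and independent of $\omega$, and consider the cocycle $L_{x,z}-L_{y,z}$. It is asymptotically stationary as $\varepsilon n\to\infty$. The mean of its $e_i$-increment is a telescoping sum. As $n\to\infty$ this mean converges to the average of $\partial_ig$ over $\xi+[0,\varepsilon]^d$, which tends to $\partial_ig(\xi)$ as $\varepsilon\to0$. If (e) failed, a diagonal sequence would contradict Lemma 4.3. ∎

## 5. Oscillation of the weight along a geodesic

Fix $\xi\in\mathcal U_0$ and $z_n\in\mathbb Z_+^d$ with $\ell(z_n)=n$ and $z_n/n\to\xi$. Let $\Gamma=\Gamma^n$ be the geodesic from $0$ to $z_n$ whose sequence of steps is lexicographically first. Let $X^h_t$ be the $h$-weight of its first $t$ steps.

**Proposition 5.1.** *There are $c,C$ such that for all large $N$, with $M=5^N$, and all $h\in\mathbb R^d$,*
$$\liminf_{n\to\infty}\frac1n\sum_{s=0}^{n-M}\mathbb P\big(|X^h_{s+M}-X^h_s|\ge M^c\big)\ge M^{-C}. \tag{5.1}$$

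We shall raise $M^c$ weights on a stretch of $\Gamma$ at an entropy cost of order $\log M$. The perturbation is built one scale at a time. At a positive fraction of the scales, either averaging over its location lowers its cost, or two copies of it can be applied at a bounded extra cost.

### 5.1. Moves

Let $\omega^0_x\le\omega^1_x$ be the ordered values of two independent copies of the weight at $x$. Let $\sigma_x\in\{0,1\}$ be independent fair coins, and put $\omega_x=\omega_x^{\sigma_x}$. The unused values form an independent copy of $\omega$. Call a level $t<n$ *available* if $\sigma_{\Gamma_t}=0$ and $\omega^1_{\Gamma_t}-\omega^0_{\Gamma_t}\ge\kappa$. For small $\kappa>0$,
$$\liminf_n\frac1n\sum_{t<n}\mathbb P(t\text{ is available})\ge2\kappa. \tag{5.2}$$

To see this, choose $g(\xi)<w<w'<\omega^*$. For $b>|w|$,
$$\omega_x\ge w-(w+b)\mathbf 1\{\omega_x\le w\}-(\omega_x+b)^- .$$
Sum along $\Gamma$ and bound the last term by (2.2), with $b$ large. It follows that the expected fraction of sites of $\Gamma$ with weight at most $w$ is bounded below. At each of them the unused value exceeds $w'$ with probability $\mathbb P(\omega_0>w')>0$. This proves (5.2).

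Now condition on $(\omega^0,\omega^1)$. Let $P$ be the uniform law of the coins in the box $[0,z_n]$, with expectation $E$. Let $\mathcal F_t$ be generated by the coins below level $t$, and let $\mathcal G_{s,t}=\mathcal F_t\vee\sigma(\Gamma_s)$ for $s\le t$. The tie-breaking rule has two consequences:

- $\Gamma_0,\dots,\Gamma_s$ are determined by $\Gamma_s$ and $\mathcal F_s$;
- flipping coins on $\Gamma$ from $0$ to $1$ does not change $\Gamma$.

A *move on $[s,t)$* draws a random set $I\subset[s,t)$ of available levels and flips the coins of $\Gamma$ at these levels. We require the conditional law of $I$ given the coins to be $\mathcal G_{t,t}$-measurable. We identify a move with its Markov kernel $R$, so $PR$ is the law after the move. Then $PR=P$ on $\mathcal G_{s,s}$. For $t\le t'\le t''$, $R$ induces a Markov kernel on the atoms of $\mathcal G_{t',t''}$.

Let $\Phi(0)=0$ and $\Phi(j)=2+\log_2j$ for $j\ge1$. Then
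$$\Phi(j+j')\ge\tfrac12\big(\Phi(j)+\Phi(j')\big)+\mathbf 1\{j+j'\ge1\}. \tag{5.3}$$
For a move started from $P$, define
$$q(R)=P(I\ne\varnothing),\qquad F(R)=E\,\Phi(\#I),\qquad\mathcal E(R)=\mathrm{Ent}(PR\mid P).$$
Finally, $P(\Gamma_s\mid\mathcal F_t)$ denotes the conditional probability of the realized value of $\Gamma_s$, and
$$Z_{s,m}=\log P(\Gamma_{s+3m}\mid\mathcal F_{s+4m})-\log P(\Gamma_s\mid\mathcal F_{s+m}).$$

**Lemma 5.2.** *For all $A,\varepsilon>0$ there is $\delta=\delta(A,\varepsilon)>0$ with the following property. Let $R^1,R^2,R^3$ be moves on $[s+m,s+2m)$, $[s+2m,s+3m)$ and $[s+4m,s+5m)$, and let $\bar R$ be their average. Suppose that*
$$E|Z_{s,m}|\le A\qquad\text{and}\qquad J:=\tfrac13\sum_i\mathcal E(R^i)-\mathcal E(\bar R)\le\delta .$$
*Then there is a move $R$ on $[s,s+5m)$ with*
$$q(R)\ge q(\bar R),\qquad F(R)\ge F(\bar R)+\tfrac23\big(q(R^1)-\varepsilon\big),\qquad\mathcal E(R)\le\mathcal E(\bar R)+11 .$$

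*Proof.* Let $\mathcal G=\mathcal G_{s+3m,s+4m}$. Given the coins, draw the sets $I^1,I^2,I^3$ of the three moves independently. Let $Q$ be the kernel that flips $I^1\cup I^2$. Flipping $I^2$ does not affect the law of $I^1$, so $Q=R^2R^1$.

We have $J=\frac13\sum_i\mathrm{Ent}(PR^i\mid P\bar R)$. By Pinsker's inequality, $PR^1$ and $PR^2$ are within $\sqrt{6\delta}$ of $PR^3$ in total variation. On $\mathcal G$ we have $PR^3=P$. Since $R^1$ acts on the atoms of $\mathcal G$,
$$\sup_{G\in\mathcal G}|PQ(G)-P(G)|\le2\sqrt{6\delta}\le5\sqrt\delta . \tag{5.4}$$

Let $\alpha$ and $\alpha'$ be the atoms of $\mathcal G$ before and after flipping $I^1\cup I^2$. The flip maps $\alpha$ injectively into $\alpha'$, so $P(\alpha')\ge P(\alpha)$. Call the flip *accepted* if
$$P(\alpha')\le2P(\alpha)\qquad\text{and}\qquad PQ(\alpha')\le2P(\alpha').$$
By (5.4), the second condition fails with probability at most $10\sqrt\delta$.

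The variable $Z=Z_{s,m}$ is $\mathcal G$-measurable, and the flip increases it by exactly $\log(P(\alpha')/P(\alpha))$. By (5.4), the truncation of $Z$ to $[-b,b]$ increases by at most $10b\sqrt\delta$ in expectation. So the first condition fails with probability at most
$$\frac A{b-1}+\frac{10b\sqrt\delta}{\log2}.$$
Choose $b$ and then $\delta$ so that the flip is accepted with probability at least $1-\varepsilon$.

Define $R$ as follows. Pick $i\in\{1,2,3\}$ uniformly. Use $I^1\cup I^2$ if $i\le2$ and the flip is accepted, and use $I^i$ otherwise. Acceptance depends only on $\alpha$ and $I^1\cup I^2$, so $R$ is a move. The bound on $q$ is clear, and the bound on $F$ follows from (5.3).

A given coin configuration in $\alpha'$ has at most one preimage in each atom $\alpha$. The density, with respect to $P$, contributed at this configuration by accepted flips is therefore at most
$$\sum_\alpha Q(\alpha,\alpha')\mathbf 1\{\text{accepted}\}\le\frac{2PQ(\alpha')}{P(\alpha')}\mathbf 1\{PQ(\alpha')\le2P(\alpha')\}\le4 .$$
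If $\rho$ is the density of $P\bar R$, the density of $PR$ is thus at most $\rho+4$. Now
$$(\rho+4)\log(\rho+4)\le\rho\log\rho+4+4\log(\rho+4).$$
Take expectations, apply Jensen's inequality, and note that $4+4\log5<11$. ∎

### 5.2. Proof of Proposition 5.1

Write $\langle\cdot\rangle$ for the average over $0\le s\le n-M$ and over $(\omega^0,\omega^1)$. For fixed $N$, all quantities averaged below are $O(\log n)$. A bounded shift of $s$ therefore changes an average by $o(1)$ as $n\to\infty$.

*The variables $Z$ are bounded on average.* Put $H(s,t)=H(\Gamma_s\mid\mathcal F_t)$. Write $Z_{s,m}=Z'-Z''$, where
$$Z'=\log\frac{P(\Gamma_s\mid\mathcal F_{s+4m})}{P(\Gamma_s\mid\mathcal F_{s+m})},\qquad Z''=\log\frac{P(\Gamma_s\mid\mathcal F_{s+4m})}{P(\Gamma_{s+3m}\mid\mathcal F_{s+4m})}\ge0 .$$
Since $Ee^{-Z'}\le1$, we have $E|Z'|\le EZ'+2$. Hence
$$E|Z_{s,m}|\le2+H(s,s+m)+H(s+3m,s+4m)-2H(s,s+4m).$$
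The function $\bar H(r)=\langle H(s,s+r)\rangle$ is nonincreasing, so
$$\langle E|Z_{s,m}|\rangle\le2+2\big(\bar H(m)-\bar H(5m)\big)+o(1).$$
The displacement $\Gamma_{s+M-1}-\Gamma_s$ takes at most $M^d$ values. Thus
$$\bar H(1)-\bar H(M)=\big\langle H(s+M-1,s+M)-H(s,s+M)\big\rangle+o(1)\le d\log M+o(1).$$
Summing over scales gives, for large $n$,
$$\sum_{k<N}\langle E|Z_{s,5^k}|\rangle\le6dN. \tag{5.5}$$

*The recursion.* We define moves $R_{k,s}$ on $[s,s+5^k)$. The move $R_{0,s}$ flips level $s$ if it is available. Its density is at most $2$, so $\mathcal E(R_{0,s})\le\log2$.

Given the moves of generation $k$, let $m=5^k$ and take
$$R^1=R_{k,s+m},\qquad R^2=R_{k,s+2m},\qquad R^3=R_{k,s+4m}.$$
Use Lemma 5.2 with $A=24d/\kappa$ and $\varepsilon=\kappa/4$. Call $(k,s)$ *eligible* if $q(R^1)\ge\kappa/2$ and $E|Z_{s,m}|\le A$. Call it *merged* if also $J\le\delta$. Let $R_{k+1,s}$ be the move $R$ of the lemma in the merged case, and $\bar R$ otherwise.

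By (5.2) and induction, $\langle q(R_{k,s})\rangle\ge2\kappa-o(1)$ for all $k\le N$. Together with (5.5), this gives
$$\sum_{k<N}\langle\mathbf 1\{(k,s)\text{ eligible}\}\rangle\ge\kappa N/4 .$$
Let $u$ be the corresponding sum for merged pairs. Always $J\ge0$, and $J>\delta$ for eligible pairs that are not merged. Therefore
$$0\le\langle\mathcal E(R_{N,s})\rangle\le\log2+11u-\delta(\kappa N/4-u)+o(1).$$
For large $N$ this forces $u\ge cN$. Each merge adds at least $\kappa/6$ to $F$, so
$$\langle F(R_{N,s})\rangle\ge cN\qquad\text{and}\qquad\langle\mathcal E(R_{N,s})\rangle\le12N .$$

*Conclusion.* Since $\Phi(\#I)\le5N$, the move $R_{N,s}$ flips at least $M^c$ coins with average probability at least $c$. It then raises $X^h_{s+M}-X^h_s$ by at least $\kappa M^c$. So the event $\{|X^h_{s+M}-X^h_s|\ge\kappa M^c/2\}$ holds either before or after the move.

The average probabilities $p_0$ and $p_1$ of this event before and after the move thus satisfy $p_0+p_1\ge c$. The entropy inequality gives $p_1\log(1/p_0)\le12N+\log2$. Hence $p_0\ge M^{-C}$. ∎

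## 6. Proof of the upper tail estimate

Fix $\xi\in\mathcal U_0$ and keep the notation $\Gamma^n$, $z_n$ and $X^h$. We shall use only the following two properties of the random paths $\Gamma^n$ from $0$ to $z_n$, and $n$ may be restricted to a subsequence:
$$n^{-1}\mathbb EX^0_n\to g(\xi),\qquad\text{and the conclusion of Proposition 5.1.} \tag{6.1}$$

### 6.1. Norms and scales defined by the path

For a sequence $f_0,\dots,f_n$ let
$$V(f)=\max_{t_0<\dots<t_k}\sum_i\big(|f_{t_{i+1}}-f_{t_i}|-1\big)^+ .$$
This is the truncated variation of Łochowski [18]. It is even and convex in $f$. It is at most the total variation of any sequence within uniform distance $1/2$ of $f$.

For $(\theta,s)\in\mathbb R^d\times\mathbb R$ define
$$\mathcal V(\theta,s)=\limsup_{n\to\infty}n^{-1}\,\mathbb EV(\theta\cdot\Gamma^n+sX^0).$$
This function is even and convex. Considering single steps and using (2.2),
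$$\xi_i(|\theta_i|-1)-C|s|\le\mathcal V(\theta,s)\le|\theta|_\infty+C|s|\qquad(1\le i\le d). \tag{6.2}$$
In particular $\mathcal V$ is finite and hence continuous. Considering the whole path gives $\mathcal V(\theta,0)\ge|\theta\cdot\xi|$.

All scales $S,T,T'$ below are real numbers at least $T_0$, where $T_0\ge1/\min_i\xi_i$ is a large constant. Define a norm on $\mathbb R^d$ by
$$\|x\|_T=\max\{\theta\cdot x:\mathcal V(\theta,0)\le1/T\}.$$
Roughly speaking, its unit ball is the region the path explores in time $T$. The bounds above and convexity give, for $S\le T$,
$$|x|/T\le\|x\|_T\le2|x|,\qquad\|\xi\|_T=1/T,\qquad\|x\|_T\le\|x\|_S\le(T/S)\|x\|_T . \tag{6.3}$$
In particular, rounding a vector to the lattice moves it by at most $2d$ in each of these norms.

Call $h$ *balanced* if $h\cdot\xi=-g(\xi)$. Let $\mu(T)$ be the least $\mu\ge1$ such that $\mathcal V(h/\mu,1/\mu)\le1/T$ for some balanced $h$. Let $h_T$ be such an $h$. The minimum is attained by (6.2) and continuity, and $\mu$ is nondecreasing. For $S\le T$,
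$$|h_T|_\infty\le C\mu(T),\qquad|(h_T-h_S)\cdot x|\le2\mu(T)\|x\|_S . \tag{6.4}$$
The first bound comes from (6.2). The second holds because $(h_T-h_S,0)/(\mu(T)+\mu(S))$ is a convex combination of $(h_T,1)/\mu(T)$ and $-(h_S,1)/\mu(S)$.

**Lemma 6.1.** *There are $0<\alpha<\beta<1$ such that $T^{2\alpha}\le\mu(T)\le T^\beta$ for all large $T$.*

*Proof.* If $\mu\le M^c/2$, then
$$V(X^h/\mu)\ge M^{-1}\sum_s\mathbf 1\{|X^h_{s+M}-X^h_s|\ge M^c\}.$$
By (5.1), $\mu(T)>M^c/2$ whenever $T>M^{C+1}$. This is the lower bound.

For the upper bound take $h\in-\partial g(\xi)$, so that $\mathbb EW^h_{0,v}\le0$ for all $v$. Fix a large integer $m$. Let bars denote quantities computed from the weights truncated to $[-m^{1/4},m^{1/4}]$. By (2.1) and (2.2), the maximum of $\sum|\omega_x-\bar\omega_x|$ over $n$-step paths has mean at most $\varepsilon_mn$, where $\varepsilon_m\le Cm^{-c}$.

If $\ell(v)=m$, the bounded difference inequality applied level by level gives
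$$\mathbb E\exp\big(m^{-3/4}(\bar W^h_{0,v}-\varepsilon_mm)^+\big)\le3 .$$
Put $k=\lfloor n/m\rfloor$. There are at most $(m+1)^{dk}$ possible sequences $(\Gamma_{im})_{i\le k}$. Independence and Jensen's inequality give
$$\mathbb E\sum_{i<k}\big(\bar X^h_{(i+1)m}-\bar X^h_{im}\big)^+\le k\big(\varepsilon_mm+Cm^{3/4}\log m\big)\le Cnm^{-c}.$$
Since $\mathbb E\bar X^h_{km}\ge-\varepsilon_mn-o(n)$, the same bound holds for absolute values when $n$ is large.

The sequence $\bar X^h_{m\lfloor t/m\rfloor}+X^h_t-\bar X^h_t$ is within $m^2/2$ of $X^h_t$. Its expected total variation is at most $Cnm^{-c}$. Hence $\mu(T)\le m^2$ for $T\le m^{2+c}/C$. ∎

Increase $T_0$ so that Lemma 6.1 holds for all $T\ge T_0$. With $\phi(x)=\min(x^\alpha,x^\beta)$, put
$$\lambda(T)=\sup_{t\ge T_0}\mu(t)\phi(T/t).$$
Then
$$\mu(T)\le\lambda(T)<\infty,\qquad k^\alpha\lambda(T)\le\lambda(kT)\le k^\beta\lambda(T)\quad(k\ge1). \tag{6.5}$$

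Call $T$ a *peak* if $\mu(T)\ge\lambda(T)/2$. There are arbitrarily large peaks. Indeed, given $T$, choose $t$ with $\mu(t)\phi(T/t)\ge\lambda(T)/2$. Then $t$ is a peak, because $\lambda(T)\ge\lambda(t)\phi(T/t)$. Also $\mu(t)t^{-\alpha}\ge T^\alpha/2$, so $t\to\infty$ with $T$.

### 6.2. Cutting the path into pieces

Let $D=2d+2$ and $c_0=1/(5(d+4))$. A path is *$(h,b)$-steady* if each of its subpaths has $h$-weight at least $-b$.

**Lemma 6.2.** *Let $T'\le T$. Suppose $\mathcal V(\theta,s)=1/T$ and $\theta\cdot\xi+sg(\xi)\ge-1/(2T)$, and put $f=\theta\cdot\Gamma^n+sX^0$. For arbitrarily large $n$, the path $\Gamma^n$ can be cut into a random number $N$ of consecutive pieces with the following properties.*

(a) *The displacements satisfy $\|v_i\|_{T'}\le D$. In particular $N\ge n/(DT')$.*

(b) *Each piece without its last step is $(h_{T'},4\mu(T'))$-steady, and on it $f$ stays within $1/2$ of its initial value.*

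(c) *The increments $\Delta_if$ over the pieces satisfy $\mathbb E\sum_i(\Delta_if)^+\ge c_0(T'/T)\,\mathbb EN$.*

*Proof.* End a piece at level $n$, or as soon as one of the following happens, measured from the start of the piece:

- the displacement has $\|\cdot\|_{T'}\ge2d$;
- $X^{h_{T'}}$ has changed by at least $2\mu(T')$;
- $f$ has changed by at least $1/2$.

This gives (a) and (b).

Choose $\theta_1,\dots,\theta_d$ in $\{\mathcal V(\cdot,0)\le1/T'\}$ with maximal determinant. By Cramer's rule, $\|x\|_{T'}\le d\max_j|\theta_j\cdot x|$. With $\Sigma=\sum_i|\Delta_if|$, it follows that
$$N\le\sum_jV(\theta_j\cdot\Gamma^n)+V\big(X^{h_{T'}}/\mu(T')\big)+2\Sigma+1 .$$
By (b), $\Sigma\ge V(f)$. Along a subsequence, then, $\mathbb E\Sigma\ge(1-o(1))n/T$, and so $\mathbb EN\le(d+4)(T/T')\,\mathbb E\Sigma$. Finally $\mathbb Ef_n\ge-(\frac12+o(1))n/T$, which gives
$$\mathbb E\sum_i(\Delta_if)^+=\tfrac12(\mathbb E\Sigma+\mathbb Ef_n)\ge\mathbb E\Sigma/5 .\qquad∎$$

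The next lemma says that few pieces can be of a kind that is unlikely at a fixed location. Fix $S\le T'$ and put
$$A_r=\{x\in\mathbb Z^d:\|x\|_S\le r\}.$$
A property of finite paths is *increasing* if it depends only on the path and the weights it collects, and persists when those weights are raised.

Let an increasing property $\mathcal P_w$ be given for each finite binary word $w$, and let $\psi$ be a random word of length $|\psi|$. Words are needed only in Section 7, and until then $\psi$ is empty. Let $G_w(z,z')$ be the event that some path from $z+A_3$ to $z'+A_3$ has $\mathcal P_w$.

A piece from $x$ to $x'$ is *marked* if it has $\mathcal P_\psi$, with or without its last step. It is *$p$-common* if there are $z\in x+A_1$ and $z'\in x'+A_1$ such that $\mathbb P(G_w(z,z'))\ge p$ for the realized value $w$ of $\psi$.

**Lemma 6.3.** *For every $\eta>0$ there is $p=p(d,\eta,T'/S)>0$ such that, for any cutting that satisfies Lemma 6.2(a), the expected number of marked pieces that are not $p$-common is at most $\eta\,\mathbb E(N+|\psi|)+o(1)$ as $n\to\infty$.*

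*Proof.* Let $\mathcal N$ be a maximal subset of $\{x\in\mathbb Z^d:\|x\|_{T'}\le D+1\}$ with pairwise $\|\cdot\|_S$-distances greater than $1$. By (6.3) and a volume comparison,
$$\#\mathcal N\le Q:=\big(1+2(D+1)T'/S\big)^d .$$
If $0=x_0,\dots,x_N$ are the cut points, we can successively choose $y_i\in x_i+A_1$ with $y_0=0$ and $y_{i+1}-y_i\in\mathcal N$.

The marked pieces that are not $p$-common witness their events $G_\psi(y_i,y_{i+1})$ disjointly. Each of these events has probability less than $p$. Sum over the sequences $(y_i)$, the sets of pieces and the words, and apply the BK inequality. The probability that $N=k$, $|\psi|=l$, and there are at least $\eta(k+l)$ such pieces, is at most
$$(2Q)^k\,2^l\,p^{\eta(k+l)}.$$
With $p^\eta=1/(4Q)$ this is at most $2^{-k-l}$. Multiply by $k$ and sum over $l\ge0$ and $k\ge n/(DT')$. ∎

### 6.3. The cost of connecting two given points

We use the norm
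$$\|Y\|_*=\sup_{\mathbb P(G)>0}\mathbb P(G)^{-1/2}\,\mathbb E[|Y|\mathbf 1_G].$$
It satisfies $\mathbb E|Y|\le\|Y\|_*\le\|Y\|_{L^2}$. It lies between $\sup_{a>0}a\,\mathbb P(|Y|>a)^{1/2}$ and twice this quantity. Let $\Lambda=4D/\min_i\xi_i$ and
$$\Delta(T)=\max\big\{\|(W^{h_T}_{0,v})^-\|_*:\ v\in\mathbb Z^d,\ \|v-\Lambda T\xi\|_T\le D\big\}.$$
All these $v$ are in $\mathbb Z^d_+$, by (6.3).

A lattice vector $v$ is the sum of the $k$ vectors $\lfloor iv/k\rfloor-\lfloor(i-1)v/k\rfloor$, $1\le i\le k$. Superadditivity therefore gives, for $k\in\mathbb N$,
$$\|v-k\Lambda T\xi\|_T\le k\quad\Longrightarrow\quad v\ge0\ \text{ and }\ \|(W^{h_T}_{0,v})^-\|_*\le k\Delta(T). \tag{6.6}$$
Put $k_1=3D$.

**Proposition 6.4.** *We have $\Delta(T)\le C\lambda(T)$ for all $T\ge T_0$.*

*Proof.* Let $T'=T/R$ and $S=T/R^j$, where $R$ and $j$ are large constants chosen below. Apply Lemma 6.3 to the property of being $(h_{T'},4\mu(T'))$-steady, with $\eta=c_0/(4DR)$. This gives a value of $p$.

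Let $\mathcal S$ be the finite set of $v\in\mathbb Z^d$ with $\|v\|_{T'}\le D$ for which a piece with displacement $v$ would be $p$-common.

*Step 1: displacements in $\mathcal S$ are cheap.* Let $v\in\mathcal S$, and let $u\in\mathbb Z^d$ satisfy $|u-2k_1\Lambda S\xi|_\infty\le1$. We claim that
$$\|(W^{h_{T'}}_{0,v+u})^-\|_*\le C_1\Delta(S)+C_2\lambda(T), \tag{6.7}$$
where $C_1$ depends only on $d$, while $C_2$ may depend on $R$ and $j$.

There are $z\in A_1$ and $z'\in v+A_1$ such that a steady path joins $z+A_3$ to $z'+A_3$ with probability at least $p$. At most $CT^d$ sites lie between these sets. By (2.1), the maximum of $\omega^-$ over these sites has $L^4$ norm at most $CT^\alpha$. By Lemma A.1 and (6.4), the best $h_{T'}$-weight $Y$ between the two sets satisfies $\|Y^-\|_{L^2}\le C(p)\lambda(T)$.

Let $o=-\lfloor u/2\rfloor$ and $o'=o+v+u$. The vectors from $o$ to $z+A_3$, and from $z'+A_3$ to $o'$, satisfy (6.6) at scale $S$ with $k=k_1$. By (6.4), replacing $h_S$ by $h_{T'}$ changes their weights by at most $2k_1\mu(T)$. Lemma A.2 now gives (6.7).

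*Step 2: the convex hull of $\mathcal S$ is large.* Let $M=4\Lambda R/c_0$. Let $x=sT\xi+y$ with $\Lambda/2\le s\le\Lambda$ and $\|y\|_T\le D$. We claim that
$$x\in M\operatorname{conv}(\mathcal S\cup\{0\}). \tag{6.8}$$
Let $a(\theta)=\max\{\theta\cdot v:v\in\mathcal S\cup\{0\}\}$. By scaling, it suffices to prove $\theta\cdot x\le Ma(\theta)$ when $\mathcal V(\theta,0)=1/T$.

If $\theta\cdot\xi<-1/(2T)$, then $\theta\cdot x\le-\Lambda/4+D\le0$. Otherwise apply Lemma 6.2 to $f=\theta\cdot\Gamma^n$. All pieces are marked, and $\theta\cdot v_i\le D$. Lemma 6.3 gives
$$c_0R^{-1}\mathbb EN\le a(\theta)\,\mathbb EN+D\eta\,\mathbb EN+o(1).$$
Hence $a(\theta)\ge c_0/(2R)$, and $\theta\cdot x\le\Lambda+D\le Ma(\theta)$.

*Step 3: the recursion.* Let $k=(d+2)D$. Choose $R\ge2k$ with $kR^{-\alpha}\le1/4$. Then choose $j$ with $MC_1R^{-j\alpha}\le1/4$ and $k_1\Lambda MR^{1-j}\le1$.

Let $v\in\mathbb Z^d$ satisfy $\|v-\Lambda T\xi\|_T\le D$. By (6.8) and Carathéodory's theorem,
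$$v-k\Lambda T'\xi=\sum_{i=0}^db_iv_i,\qquad v_i\in\mathcal S,\quad b_i\ge0,\quad\sum_ib_i\le M .$$
Use each $v_i$ exactly $\lfloor b_i\rfloor$ times. To each use attach a vector $u$ as in Step 1, taking these vectors to be the successive increments of $l\mapsto\lfloor2lk_1\Lambda S\xi\rfloor$. Their sum has $\|\cdot\|_{T'}$-norm at most $2d+2k_1\Lambda MS/T'\le D$.

What remains of $v$ is then within $(d+1)D+D=k$ of $k\Lambda T'\xi$ in the norm $\|\cdot\|_{T'}$. So (6.6) applies to it at scale $T'$. Add the costs and use (6.4) to pass from $h_{T'}$ to $h_T$. For $T\ge R^jT_0$ we obtain
$$\Delta(T)\le k\Delta(T/R)+MC_1\Delta(T/R^j)+C\lambda(T).$$
Divide by $\lambda(T)$ and use (6.5):
$$\frac{\Delta(T)}{\lambda(T)}\le\frac14\,\frac{\Delta(T/R)}{\lambda(T/R)}+\frac14\,\frac{\Delta(T/R^j)}{\lambda(T/R^j)}+C .$$
The ratio $\Delta/\lambda$ is bounded on bounded intervals, so it is bounded. ∎

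### 6.4. Gains at a peak

**Lemma 6.5.** *There is $c_1>0$ with the following property. For every peak $T$, every balanced $h$, and arbitrarily large $n$, the path $\Gamma^n$ can be cut into $N$ pieces with $\|v_i\|_T\le D$ so that the expected number of pieces of $h$-weight at least $c_1\mu(T)$ is at least $c_1\mathbb EN$.*

*Proof.* Write $\mu=\mu(T)>1$. By continuity and the minimality of $\mu$, there is $\nu\ge\mu$ with $\mathcal V(h/\nu,1/\nu)=1/T$. By (6.2), $|h|_\infty\le C\nu$. Apply Lemma 6.2 with $T'=T$ and $f=X^h/\nu$. If $x$ is the last site collected by the $i$th piece, then $\Delta_if\le C+\omega_x^+/\mu$.

Let $k\ge1$. Counting single steps in the definition of $\mu(kT)$ gives, for large $n$,
$$\mathbb E\sum_{t<n}\big(\omega_{\Gamma_t}-C\mu(kT)\big)^+\le\frac{2\mu(kT)\,n}{kT}.$$
At a peak, $\mu(kT)\le2k^\beta\mu$. Since $N\ge n/(DT)$,
$$\mathbb E\sum_i(\Delta_if-Ck^\beta)^+\le4Dk^{\beta-1}\,\mathbb EN .$$
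Fix $k$ with $4Dk^{\beta-1}\le c_0/2$. By Lemma 6.2(c),
$$\mathbb E\sum_i\min\big((\Delta_if)^+,Ck^\beta\big)\ge c_0\,\mathbb EN/2 .$$
So the expected number of pieces with $\Delta_if\ge c_0/4$ is at least $c_0\mathbb EN/(4Ck^\beta)$. ∎

For $\delta,p\in(0,1)$ consider the following condition, in which $A_{2D}$ is defined with $S=\delta T$.

**Condition $\mathrm G(\delta,p)$.** For every sufficiently large peak $T$ and every balanced $h$, there are $z,z'\in\mathbb Z^d$ with $\|z'-z\|_T\le D+2$ such that, with probability at least $p$, some path from $z+A_{2D}$ to $z'+A_{2D}$ has $h$-weight at least $c_1\mu(T)$.

By Lemma 6.5, and Lemma 6.3 with $\eta=c_1/2$, for every $\delta$ this condition holds with some $p>0$. Theorem 3.4 therefore follows from the next proposition.

**Proposition 6.6.** *For every $K$ there are $\delta\in(0,1)$ and $k\in\mathbb N$ such that, for every $p$, Condition $\mathrm G(\delta,p)$ implies the conclusion of Theorem 3.4 with probability $p^k/2$.*

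*Proof.* Let $T$ be a large peak, $\mu=\mu(T)$, $S=\delta T$ and $\eta=c_1/(8k_1)$. Let $\varepsilon>0$ be a number chosen at the end. By Proposition 6.4 and (6.5), $\Delta(S)\le C\delta^\alpha\mu$. By (6.6) we can choose $\delta=\delta(\varepsilon)$ so that
$$\|v-k_1\Lambda S\xi\|_S\le k_1\quad\Longrightarrow\quad\mathbb P(W^{h_S}_{0,v}<-\eta\mu)\le\varepsilon . \tag{6.9}$$
Put $p'=(1-\varepsilon)^2p$. Fix an integer $r\ge2k_1\Lambda+4D$ and let $\mathcal D=\{v\in\mathbb Z_+^d:\|v\|_T\le r\}$.

*Step 1: for each balanced $h$ there is $v\in\mathcal D$ with $\mathbb P(W^h_{0,v}\ge\eta\mu)\ge p'$.* Let $\rho$ be the maximum of $(h-h_S)\cdot y$ over $\|y\|_S\le1$, attained at $y_0$. Recall that $(h-h_S)\cdot\xi=0$.

If $\rho>\eta\mu$, take $v=\lfloor k_1\Lambda S\xi+Dy_0\rfloor$. Then $W^h_{0,v}\ge W^{h_S}_{0,v}+2\rho$, and (6.9) suffices.

If $\rho\le\eta\mu$, take $z,z'$ from $\mathrm G(\delta,p)$ and let $u=\lfloor k_1\Lambda S\xi\rfloor$. Consider a connection from $z-u$ to a site of $z+A_{2D}$, or from a site of $z'+A_{2D}$ to $z'+u$. By (6.9), with probability at least $1-\varepsilon$ its best $h$-weight is at least $-(1+k_1)\eta\mu\ge-c_1\mu/4$. Lemma A.2 gives the claim with $v=z'-z+2u$.

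*Step 2: cancelling the transversal displacements.* For $v\in\mathcal D$ let $w(v)$ be the largest $w$ with $\mathbb P(W^{h_T}_{0,v}\ge w)\ge p'$. Step 1 says that
$$\max_{v\in\mathcal D}\big(w(v)+\theta\cdot v\big)\ge\eta\mu\qquad\text{for all }\theta\perp\xi .$$
It follows that the convex hull of $\{(v,w(v)):v\in\mathcal D\}$ meets the set $\{(s\xi,w):s\in\mathbb R,\ w\ge\eta\mu\}$. Otherwise strict separation would give $\theta\perp\xi$ and $b\ge0$ with $\theta\cdot v+bw(v)<b\eta\mu$ for all $v\in\mathcal D$. The case $b=0$ is impossible because $0\in\mathcal D$, and $b>0$ contradicts the display.

Thus there are $v_1,\dots,v_{d+2}\in\mathcal D$ and a probability vector $(b_i)$ with
$$\sum_ib_iv_i=s\xi,\qquad0\le s\le rT,\qquad\sum_ib_iw(v_i)\ge\eta\mu .$$

*Step 3: concatenation.* For $m\in\mathbb N$, round each $mb_i$ up or down to an integer $n_i$ so that $n_iw(v_i)\ge mb_iw(v_i)$. Then $\sum_in_i\le k:=m+d+2$. Put
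$$k_2=(d+2)r+2d,\qquad t=ms+k_2\Lambda T,\qquad v=\lfloor t\xi\rfloor .$$
The remainder $v-\sum_in_iv_i$ satisfies (6.6) at scale $T$ with $k_2$ in place of $k$. With probability at least $3/4$ its best $h_T$-weight is at least $-2k_2\Delta(T)\ge-C\mu$.

Successive segments use different levels and are independent. Hence, by (6.4),
$$\mathbb P\big(L_{0,v}-tg(\xi)\ge(m\eta-C)\mu\big)\ge\tfrac34(p')^k .$$
On the other hand, $T\le t/\Lambda\le CmT$. Proposition 6.4, (6.4) and (6.5) give
$$\mathbb E\big(L_{0,v}-tg(\xi)\big)^-\le\Delta(t/\Lambda)+C\mu(t/\Lambda)\le Cm^\beta\mu .$$

The constants $C$ here do not depend on $m$, $\varepsilon$ or $p$. Since $\beta<1$, we can choose $m$ so that $a=(m\eta-C)\mu\ge KCm^\beta\mu$. Then choose $\varepsilon$ so that $\frac34(1-\varepsilon)^{2k}\ge\frac12$. Both $t$ and $a$ tend to infinity along the peaks. ∎

## 7. Strict concavity and classification

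### 7.1. Strict concavity

A flat segment would leave room for many independent attempts at the same gain. We show that this would push the mean passage time above the shape function.

*Proof of Theorem 3.2.* Suppose $g$ is affine on $[\zeta,\zeta']\subset\mathcal U_0$, where $y=\zeta-\zeta'\ne0$. Let $\xi$ be the midpoint. Let $\Gamma^n$ consist of a geodesic of $\lfloor n/2\rfloor$ steps in direction $\zeta$, chosen as in Section 5, followed by a geodesic of $\lceil n/2\rceil$ steps in direction $\zeta'$.

These paths satisfy (6.1), by flatness and by Proposition 5.1 applied to the first half. So Section 6 applies to them. Now $\mathcal V(\theta,0)\ge(|\theta\cdot\zeta|+|\theta\cdot\zeta'|)/2$, and therefore
$$\|y\|_S\le2/S . \tag{7.1}$$

From the outset, restrict $n$ to a subsequence along which the limits
$$\kappa_j=\lim_n\frac{2^j}n\sum_{i<\lfloor n/2^j\rfloor}4^{-j}\,\mathbb E\big|\Gamma^n_{(i+1)2^j}-\Gamma^n_{i2^j}\big|_2^2$$
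exist for all $j$. For $j<J$, the difference $\kappa_j-\kappa_J$ is the limiting mean square difference between the velocity on a dyadic interval of length $2^j$ and the velocity on the dyadic interval of length $2^J$ that contains it. In particular $\kappa_j$ is nonincreasing and converges.

We claim that $\mathrm G(\delta,p)$ holds for all $\delta,p\in(0,1)$. Let $R$ be a large power of two. Given a peak $T$, let $m=2^j\in[T/R,2T/R)$, and divide the levels into blocks of length $2^J=R^2m$.

Call a block *straight* if, at each multiple of $m$ in it, $\Gamma^n$ is within Euclidean distance $m$ of the linear interpolation between its positions at the ends of the block. By Chebyshev's inequality, the expected fraction of blocks that are not straight is at most $R^4(\kappa_j-\kappa_J)+o(1)$ as $n\to\infty$. For fixed $R$ this bound tends to $0$ as $T\to\infty$.

Let the word $\psi$ record, block by block, whether the block is straight, together with increments of $\lfloor\Gamma^n_t/m\rfloor$. For a straight block record only the total increment, using $C\log R$ bits. For any other block, including an incomplete last one, record the increments between all multiples of $m$, using $CR^2$ bits.

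This word determines every $\Gamma^n_t$ up to distance $Cm$. If $R$, then $T$, and then $n$ are large, we have $\mathbb E|\psi|\le n/T$.

For balanced $h$, let $\mathcal P_w$ be the property that a path has $h$-weight at least $c_1\mu(T)$ and lies in the tube of radius $Cm$ described by $w$. The cutting in Lemma 6.5 has $\mathbb E|\psi|\le D\,\mathbb EN$. Apply Lemma 6.3 with $\eta=c_1/(2D+2)$. We obtain $w,z,z'$ with $\|z'-z\|_T\le D+2$ and
$$\mathbb P(G_w(z,z'))\ge p_0,$$
where $p_0>0$ depends on $\delta$ but not on $R$.

Translate this event by lattice vectors $y_i$ of level zero with $|y_i-iC'my|_\infty\le1$, for $0\le i\le S/(2C'm)$. If the constant $C'$ is large, the translated tubes are disjoint, so the translated events are independent. There are at least $c\delta R$ of them.

By (7.1), $\|y_i\|_S\le2d+1$. Each translated event therefore supplies a path from $z+A_{2D}$ to $z'+A_{2D}$ of $h$-weight at least $c_1\mu(T)$. Such a path exists with probability at least $1-(1-p_0)^{c\delta R}$. Taking $R$ large proves the claim.

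Apply Proposition 6.6 with $K=8$, and choose $p$ with $p^k\ge1/2$. Then
$$\mathbb EL_{0,v_j}-t_jg(\xi)\ge a_j/4-a_j/8\to\infty .$$
This contradicts $\mathbb EL_{0,v_j}\le g(v_j)\le t_jg(\xi)+C$. ∎

### 7.2. Directions and classification

Let $B$ be a generalized Busemann function on an ergodic extension, and let $\gamma$ be a semi-infinite $B$-geodesic from $x$. Then $L_{x,\gamma_n}=B(x,\gamma_n)$. By the shape theorem, Lemma A.3 and (2.4), almost surely every limit point $\zeta$ of $\gamma_n/n$ satisfies
$$\mathbf m(B)\cdot\zeta=g(\zeta). \tag{7.2}$$

*Proof of Theorem 3.1(c).* For $B=B^\xi$, (7.2) shows that $g$ is affine on $[\xi,\zeta]$. Since $\mathcal U_0$ is relatively open, Theorem 3.2 gives $\zeta=\xi$. ∎

*Proof of Theorem 3.3.* Suppose first that the law of $(\omega,B)$ is ergodic, and take $\zeta$ as in (7.2). If $\zeta\in\operatorname{ri}\mathcal U$, then $B=B^\zeta$ by Proposition 4.2. It remains to exclude $\zeta_i=0$ for some $i$.

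In that case, work in the coordinate sublattice spanned by the support of $\zeta$. Theorem 3.4 holds there; if the sublattice is a line, its conclusion follows from the central limit theorem. Take $K=4$, and choose $k$ with $(1-p)^k\le1/2$.

The passage times $L_{le_i,\,v_j+le_i}$, $0\le l<k$, are independent. So the expectation of their maximum is at least $t_jg(\zeta)+a_j/2-a_j/4$. For each $l$,
$$B(0,v_j)\ge L_{le_i,\,v_j+le_i}-|B(0,le_i)|-|B(v_j,v_j+le_i)| .$$
Hence $\mathbf m(B)\cdot v_j\ge t_jg(\zeta)+a_j/4-O(1)$, which contradicts (7.2).

In general, apply this to each ergodic component. By Theorem 3.2, $\nabla g$ is injective on $\operatorname{ri}\mathcal U$. So $\zeta$ is a measurable function of the mean vector of the component. ∎

## Appendix A. Technical lemmas

In the first two lemmas $A,A'\subset\mathbb Z^d$ are finite, $h$ is fixed, and
$$Y=\max\{W^h_{x,y}:x\in A,\ y\in A',\ x\le y\}.$$

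### A.1. From positive probability to a lower tail bound

**Lemma A.1.** *Let $\mathcal R$ be the set of sites on paths from $A$ to $A'$, and let $b>0$. If an $(h,b)$-steady path from $A$ to $A'$ exists with probability at least $p>0$, then*
$$\|Y^-\|_{L^2}\le C(p)\Big(b+|h|_\infty+\big\|\max_{x\in\mathcal R}\omega_x^-\big\|_{L^4}\Big).$$

*Proof.* Let $\mathcal C_0=A\cap\mathcal R$. Let $\mathcal C_{j+1}$ be the set of endpoints of steady paths in $\mathcal R$, possibly of length zero, that start in $\mathcal C_j$ or one step ahead of $\mathcal C_j$. These sets increase.

Initial segments of steady paths are steady, and a path does not collect its last site. So the construction of $\mathcal C_j$ inspects only weights in $\mathcal C_j$. Hence the event $\{\mathcal C_j=\mathcal C\}$ depends only on the weights in $\mathcal C$.

Suppose $\mathcal C\supset\mathcal C_0$ misses $A'$. Consider the event that a steady path in $\mathcal R\setminus\mathcal C$ starts one step ahead of $\mathcal C$ and ends in $A'$. It is independent of the weights in $\mathcal C$. It has probability at least $p$, since any steady path from $A$ to $A'$ contains such a path after its last visit to $\mathcal C$.

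Thus the first $J$ with $\mathcal C_J\cap A'\ne\varnothing$ satisfies $\mathbb P(J>j)\le(1-p)^j$. Finally $Y\ge-J(b+|h|_\infty+\max_{\mathcal R}\omega^-)$, and the Cauchy–Schwarz inequality completes the proof. ∎

### A.2. Attaching endpoints

**Lemma A.2.** *Let $o\le x$ for all $x\in A$, and $y\le o'$ for all $y\in A'$. Suppose that $\mathbb P(W^h_{o,x}<-a)\le\varepsilon$ and $\mathbb P(W^h_{y,o'}<-a)\le\varepsilon$ for all these $x,y$, where $\varepsilon\le1$. Then for every $w$,*
$$\mathbb P(W^h_{o,o'}\ge w-2a)\ge(1-\varepsilon)^2\,\mathbb P(Y\ge w).$$
*Consequently, if all the variables $(W^h_{o,x})^-$ and $(W^h_{y,o'})^-$ have $\|\cdot\|_*\le\rho$, then*
$$\|(W^h_{o,o'})^-\|_*\le6\big(\|Y^-\|_{L^2}+2\rho\big).$$

*Proof.* On $\{Y\ge w\}$, choose $x\in A$ of highest level from which a path of $h$-weight at least $w$ reaches $A'$. Break ties in a fixed order. The event that a given $x$ is chosen depends on levels $\ell(x)$ and above, so it is independent of $W^h_{o,x}$. Therefore
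$$\mathbb P\Big(\max_{y\in A',\,y\ge o}W^h_{o,y}\ge w-a\Big)\ge(1-\varepsilon)\,\mathbb P(Y\ge w).$$
On this event, choose $y\in A'$ of lowest level with $W^h_{o,y}\ge w-a$. The event that a given $y$ is chosen is independent of $W^h_{y,o'}$. This proves the first claim.

Taking $w=-a$ gives $\mathbb P(W^h_{o,o'}<-3a)\le\mathbb P(Y<-a)+2\rho^2/a^2$, which implies the second. ∎

### A.3. A one-sided shape theorem for cocycles

The next lemma is a weak form of the cocycle shape theorem used in [12, 14].

**Lemma A.3.** *If $B$ is a generalized Busemann function on an ergodic extension, then almost surely $B(0,y)\ge\mathbf m(B)\cdot y-o(|y|)$ as $|y|\to\infty$ in $\mathbb Z_+^d$.*

*Proof.* For $q\in\mathbb Z_+^d$, $B(0,jq)/j$ converges almost surely and in $L^1$ by the ergodic theorem. The difference
$$B(x,x+jq)-B(0,jq)=B(jq,jq+x)-B(0,x)$$
is tight in $j$. So the limit is invariant under all shifts and equals $\mathbf m(B)\cdot q$.

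Fix $k$. Given $y$, let $j=\lceil|y|/k\rceil$ and $q=\lfloor y/j\rfloor$. Then $|q|\le k$ and $|y-jq|\le dj$. We have $B(0,y)\ge B(0,jq)-\sum\omega_x^-$, where the sum is along a fixed path from $jq$ to $y$.

By (2.1), this sum exceeds $Cj$ with probability that decays faster than any power of $j$. The Borel–Cantelli lemma gives
$$\liminf_{|y|\to\infty}\frac{B(0,y)-\mathbf m(B)\cdot y}{|y|}\ge-\frac{C(1+|\mathbf m(B)|)}k .$$
Let $k\to\infty$. ∎
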